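\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Ithm}{Theorem}
\newtheorem{Icor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem*{hyp}{Hypothesis}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}\newcommand{\cO}{\mathcal O}\newcommand{\m}{\mathfrak m}
\newcommand{\bT}{\mathbf T}\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}
\newcommand{\cM}{\mathcal M}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\uf}{\varpi}\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
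\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\chr}{char}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[Anticyclotomic Iwasawa theory at non-split primes]
{On the anticyclotomic main conjecture for modular forms at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight whose residual representation is irreducible
at $p$, and let $K$ be an imaginary quadratic field in which $p$ is inert or
ramified. The weight and the level at $p$ are arbitrary. Under a Heegner hypothesis
and conditions on the residual representation, we construct a rank two module of
bounded Heegner classes over the anticyclotomic tower. We prove the Euler system
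divisibility in the main conjecture, the vanishing of the $\mu$-invariant, and
Mazur's conjecture for Heegner cycles. The divisibility is an equality exactly when
Kolyvagin's conjecture holds modulo $p$. This gives the full main conjecture at
inert primes for every $f$ congruent to a semistable elliptic curve.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $p\ge5$ be a prime and let $K$ be an imaginary quadratic field of discriminant
$D<-4$. We assume that
\begin{equation*}\tag{NS}
p\text{ is inert or ramified in $K$ and does not divide the class number of }K.
\end{equation*}
Let $K_\infty=\bigcup_jK_j$ be the anticyclotomic $\Z_p$-extension, with group
$\Gamma$, and put $\Gamma_j=\Gamma^{p^j}$. Class field theory identifies
$K_p^\times/\Q_p^\times$ with $\Delta\times\Gamma$, where $\Delta$ has order $p+1$
or $2$.

Let $f\in S_k(\Gamma_0(Np^s))$ be a newform, with $k\ge2$ even, $s\ge0$ and
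$p\nmid N$. Let $\cO$ be the ring of integers of a $p$-adic field containing its
coefficients, with uniformizer $\uf$ and residue field $\F$. Let $T$ be a lattice in
the twist of the Galois representation of $f$ whose determinant is the cyclotomic
character, and put $\rb=T/\uf$. The following hypotheses are in force throughout.

\begin{hyp}[Heeg]
Every prime $\ell\mid N$ splits in $K$ and satisfies $\ell^2\not\equiv1\pmod p$.
\end{hyp}
\begin{hyp}[Irr]\hfill
\begin{enumerate}
\item The image of $\rb$ contains a conjugate of $\SL_2(\F_p)$.
\item The conductor of $\rb$ is $N$.
\item The restriction of $\rb$ to $G_{\Q_p}$ is absolutely irreducible.
\end{enumerate}
\end{hyp}

There is no condition on $k$, on $s$ or on the slope, so $f$ may be supercuspidal at
$p$. For a fixed non-CM form whose level is a product of split primes, the
hypotheses hold at all but finitely many non-ordinary primes that do not split in $K$.

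Put $\Lambda=\cO[[\Gamma]]$, let $\bT=T\otimes\Lambda$ be the anticyclotomic
deformation, and set
\[
\bH^i=H^i(G_{K,Np},\bT),\qquad \bH_p=H^1(K_p,\bT).
\]
The classes of Heegner cycles of $p$-power conductor are not norm compatible. We
recover bounded classes from the representation $\Pi$ of $\PGL_2(\Q_p)$ that $T$ cuts
out of the completed cohomology of modular curves. The module
\[
\bM=\varprojlim_j\Pi^{\Delta\Gamma_j}
\]
is free of rank two over $\Lambda$, and evaluation at CM points defines a
$\Lambda$-linear map $z:\bM\to\bH^1$. The classes of Heegner cycles occur among its
specializations. We state the main conjecture in the form given by Kato
\cite[Conjecture 12.10]{Ka} for the cyclotomic tower, which involves neither a
$p$-adic $L$-function nor a local condition at $p$.

\begin{conj}\label{MC}
The modules $\bH^2$ and $\bH^1/z(\bM)$ are $\Lambda$-torsion and have the same
characteristic ideal.
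\end{conj}

Let $\bar z_n$ be the Kolyvagin derivatives of $z$ modulo the maximal ideal of
$\Lambda$ (see \S\ref{der}). They depend only on $\rb$ and $K$. By
\emph{Kolyvagin's conjecture modulo $\uf$} we mean the statement
\begin{equation*}\tag{Kol}
\bar z_n\neq0\text{ for some }n.
\end{equation*}

\begin{Ithm}\label{main}
Assume (NS), (Heeg) and (Irr).
\begin{enumerate}
\item The map $\loc_p\circ z:\bM\to\bH_p$ is injective modulo $\uf$.
\item $\bH^1$ is free of rank two, and $\bH^2$ is torsion with $\mu$-invariant zero.
\item $\chr_\Lambda(\bH^2)$ divides $\chr_\Lambda(\bH^1/z(\bM))$.
\item These two ideals are equal if and only if (Kol) holds.
\end{enumerate}
\end{Ithm}

In particular the truth of Conjecture \ref{MC} depends only on $\rb$ and $K$. Part
(1) gives Mazur's conjecture in higher weight at non-split primes.

\begin{Icor}\label{mazur}
For all but finitely many finite order characters $\chi$ of $\Gamma$, the Heegner
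class attached to a non-zero $\chi$-eigenvector in the local representation
$\pi_{f,p}$ is non-zero, and remains so after localization at $p$. If $s=0$, this
class is the $\chi$-component of the $p$-adic Abel--Jacobi image of the Heegner
cycle whose conductor is that of $\chi$.
\end{Icor}

\begin{Ithm}\label{equality}
Suppose moreover that $\rb\simeq E[p]\otimes\F$ for an elliptic curve $E/\Q$ of
conductor $N$, and that one of the following holds:
\begin{enumerate}
\item $E$ is semistable and $p$ is inert in $K$;
\item the Heegner point $y_K$ does not lie in $pE(K)$.
\end{enumerate}
Then Conjecture \ref{MC} holds for $f$, whatever $k$ and $s$ are.
\end{Ithm}

We do not prove (Kol) for every $\rb$. Outside the cases of Theorem \ref{equality},
the equality in Conjecture \ref{MC} is therefore only reduced to (Kol). The proofs
pass through a local decomposition of the type conjectured by Rubin \cite{Ru87} for
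local units.

\begin{Ithm}\label{local}
There are two CM points, depending only on $\rb$ and $K$, such that evaluation at
them gives an isomorphism $(b_1,b_2):\bM\oplus\bM\to\bH_p$.
\end{Ithm}

\subsection{Strategy of the proof}
\begin{itemize}
\item In Section 2 we construct $\bM$ and $z$. Every CM point of conductor prime to
$p$ also gives a local map $\bM\to\bH_p$. Let $\Sigma$ be the module that these maps
span, and let $\bar\Sigma$ be its image modulo the maximal ideal. The space
$\bar\Sigma$ depends only on $\rb$ and $K$.
\item In Section 3 we use Ihara's theorem and Kolyvagin classes to show that
$\bar\Sigma\varphi$ has dimension at least two for every non-zero vector $\varphi$.
\item In Section 4 we show that $\dim\bar\Sigma\le2$. For this we may replace $f$ by
a congruent form, and we choose one of weight two and slope less than $1/2$. A growth
estimate then extends the isotropy of Kummer classes from smooth vectors to all of
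$\bM$. The two bounds together give Theorem \ref{local}.
\item In Section 5 we prove Theorem \ref{main}(1) from the algebraic independence,
in characteristic $p$, of the branches through the supersingular reductions of
conjugate CM points.
\item Section 6 contains the Euler system argument. The reciprocity law at an
auxiliary prime is an identity of $2\times2$ matrices. Taking its determinant lets
us run an induction with no local condition at $p$.
\item In Section 7 we deduce Corollary \ref{mazur}, and we verify (Kol) in the cases
of Theorem \ref{equality} by means of the reciprocity laws at level raising primes.
\end{itemize}

\subsection{Historical remark}
The main conjecture for Heegner points is due to Perrin-Riou \cite{PR87}. Howard
\cite{Ho} proved one divisibility at ordinary primes, using the solution of Mazur's
conjecture by Cornut \cite{Co} and Vatsal \cite{Va}. For ordinary forms of higher
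weight see \cite{CH,LPV}. Kataoka and Sano \cite{KS} reformulated the ordinary
conjecture in terms of an element of rank two.

At inert supersingular primes, signed main conjectures were studied by
Burungale--B\"uy\"ukboduk--Lei \cite{BBL} and Bertolini--Longo--Venerucci
\cite{BLV}. These works, like that of Lei--Zhao \cite{LZ}, require an elliptic curve
with $a_p=0$ in the inert case. The reason is that they use the local points which
Burungale--Kobayashi--Ota \cite{BKO} obtained from quasi-canonical liftings in their
proof of Rubin's conjecture. CM curves at ramified primes are treated in \cite{BKNO}.
Marannino and Zerman \cite{MZ} recently proved one divisibility over the algebra of
distributions for non-ordinary forms of weight two and level prime to $p$, with $p$
unramified in $K$. They point out in \cite[\S1.5]{MZ} that in higher weight at inert
primes the non-vanishing of the Heegner class would have to be postulated. We do not
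compare Conjecture \ref{MC} with the signed or the analytic formulations here.

Several of our tools have earlier sources. The restriction of supersingular
representations to tori was studied by Morra \cite{Mo} and Chen--Wang \cite{CW}.
Our use of Ihara's theorem and of the genus subgroup follows \cite{Co,Va}. Section 5
is modelled on Hida's approach to $\mu$-invariants at ordinary CM points \cite{Hi},
with a monodromy argument in the style of Edixhoven \cite{Ed}. Core vertices and
exterior powers of Selmer groups come from \cite{MR,BSS}, and the descent in Section
7 from \cite{Zh,Sw}.

\subsection{Notations and conventions}
We write $K[c]$ for the ring class field of conductor $c$ and $K[\infty]$ for the
union of all of them. We fix embeddings $\bar\Q\subset\bar\Q_\ell$ and put
$L=K[\infty]K_p$, so that $\Gal(L/K_p)=\Delta\times\Gamma$. Complex conjugation is
denoted by $\tau$. We fix a generator $\gamma=1+X$ of $\Gamma$, put
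$\omega_j=\gamma^{p^j}-1$, and let $\iota$ be the involution of $\Lambda$ inverting
$\gamma$. A bar denotes reduction modulo $(\uf,X)$. All constructions commute with
finite extensions of $\cO$, and we enlarge $\cO$ when convenient.

The field $L$ is Galois over $\Q_p$ and does not contain $\mu_p$. Hence
$H^0(L,\rb)=0$ by (Irr), and we use inflation-restriction freely for subfields of $L$
and of $K[\infty]$. By local duality, $\bH_p$ is free of rank four and
$\bar\bH_p=H^1(K_p,\rb)$. If $\ell\mid N$ and $\rb$ has inertia invariants at $\ell$,
then Frobenius acts on them by $\pm\ell$. Thus (Heeg) gives $H^i(K_v,\rb)=0$ for all
$i$ and all $v\mid N$.

\section{Completed cohomology and Heegner classes}
\subsection{The representation $\Pi$}
Let $G=\PGL_2$ and $G_p=G(\Q_p)$. For $U\subset G_p$ compact open, let $X_U$ be the
smooth proper modular curve over $\Z[1/Np]$ of level $U$ at $p$ and $\Gamma_0(N)$
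elsewhere, and let $J_U$ be its Jacobian. Let $a_\ell$ be the trace of Frobenius on
$T$, and let $\m$ be the maximal ideal attached to $\rb$ in the Hecke algebra
generated by the $T_\ell$ with $\ell\nmid Np$. Since $\m$ is not Eisenstein, the
Leray spectral sequence gives
\begin{equation}\label{tors}
H^1_{\text{\'et}}(X_U,T/\uf^m)_\m=\Hom_{G_\Q}(\mathrm{Ta}_pJ_U,T/\uf^m).
\end{equation}
For the same reason these groups inject into the geometric cohomology of any modular
curve of higher level, and level $U$ is recovered from a smaller level at $p$ by
taking $U$-invariants. By the Eichler--Shimura relation $T_\ell$ acts on
\eqref{tors} by $a_\ell$.

We regard an element $\varphi$ of \eqref{tors} as a torsor on $X_U$. It has a
\emph{value} in $H^1(F,T/\uf^m)$ at each point of $X_U(F)$. Fix a prime
$\ell_0\equiv1\pmod p$ not dividing $N$ with $a_{\ell_0}\not\equiv2\pmod\uf$, and let
\[
\jmath:X_U\to J_U,\qquad x\mapsto(T_{\ell_0}-\ell_0-1)x.
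\]
The torsor on $J_U$ defined by $\varphi$ pulls back under $\jmath$ to a Hecke
eigenclass, which must be $(a_{\ell_0}-\ell_0-1)\varphi$. So, up to a fixed unit,
\begin{equation}\label{kum}
\text{the value of $\varphi$ at $x$ is the image under $\varphi$ of the Kummer class
of }\jmath(x).
\end{equation}
We define two representations of $G_p$ by
\[
\Pi=\varprojlim_m\varinjlim_UH^1_{\text{\'et}}(X_U,T/\uf^m)_\m,\qquad
\pi=\varinjlim_UH^1_{\text{\'et}}(X_U,\rb)_\m.
\]

\begin{prop}\label{pi}
The representation $\pi$ is irreducible and supersingular, $\Pi$ is torsion free,
and $\Pi/\uf=\pi$.
\end{prop}
\begin{proof}
By local-global compatibility (\cite{Em11}; see \cite[Theorem 7.4]{CEG} for minimal
level), the multiplicity space of $\rb$ in the mod $\uf$ cohomology of the tower of
tame level $\Gamma_1(N)$ is the irreducible supersingular representation attached to
$\rb|_{G_{\Q_p}}$. The hypotheses of that theorem follow from (Irr) and from
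$\ell\not\equiv-1\pmod p$ for $\ell\mid N$. This space contains $\pi$. By
\eqref{tors}, $\Pi$ is torsion free and $\Pi/\uf\subset\pi$. Finally $\Pi\ne0$,
because $\Pi[1/p]$ contains $\Sym^{k-2}\otimes\det^{1-k/2}\otimes\pi_{f,p}$ by
\cite{Em06}. So both inclusions are equalities.
\end{proof}

\subsection{Restriction to the torus}
By (Heeg) we may embed $K$ in $M_2(\Q)$ so that $\cO_K$ lies in the standard Eichler
order of level $N$. Let $S\subset G$ be the resulting torus. Then
$S_p=S(\Q_p)=\Delta\times\Gamma$.

\begin{lm}\label{cofree}
As an $\F[[X]]$-module, $\pi^\Delta\simeq(\F((X))/\F[[X]])^2$.
\end{lm}
\begin{proof}
By \cite{Br}, $\pi$ is the cokernel of the Hecke operator $\mathsf T$ on the compact
induction of a twist $\sigma$ of $\Sym^r\F^2$, where $0\le r\le p-1$. The induction
is a sum of copies of $\sigma$ indexed by the vertices of the tree. Let $C_n$ be the
$\Delta$-invariants of the part at distance $n$ from the vertex, or the edge, fixed
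by $S_p$.

For $n\ge1$ the vertices at distance $n$ form one $S_p$-orbit. The stabilizer is
$\Gamma_{n-1}$ in the inert case and $\Gamma_n$ in the ramified case. Its generator
acts on $\sigma$ through a non-trivial unipotent matrix, hence by one Jordan block.
So $C_n$ is cyclic over $\F[[X]]$, and $\dim C_{n+1}=p\dim C_n$.

The component of $\mathsf T$ along an edge has rank one. It evaluates a polynomial
of degree $r$ at the point of $\mathbf P^1(\F_p)$ given by the edge, and its image
is spanned by the $r$-th power of the corresponding linear form. Each vertex has at
least $p>r$ outward edges. Therefore the component $C_n\to C_{n+1}$ of $\mathsf T$ is
injective and the component $C_{n+1}\to C_n$ is surjective. The only other component
is $C_0\to C_0$, in the ramified case.

It follows that $\pi^\Delta$ is an extension of the cokernel of
$C_{\rm even}\to C_{\rm odd}$ by the cokernel of $C_{\rm odd}\to C_{\rm even}$. By
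the surjectivity, each cokernel is the increasing union of the images of the $C_n$ of
one parity. By the injectivity, the image of $C_n$ has dimension at least
$\dim C_n-\dim C_{n-1}$. An increasing union of finite cyclic modules of unbounded
length is isomorphic to $\F((X))/\F[[X]]$, and this module is injective.
\end{proof}

The Pontryagin dual of $\Pi^\Delta/\uf^m$ is flat over $\cO/\uf^m$. By Lemma
\ref{cofree} it is therefore free of rank two over $\Lambda/\uf^m$. Hence the limit
$\bM=\varprojlim\Pi^{\Delta\Gamma_j}$ along the trace maps is free of rank two, and
\begin{equation}\label{M}
\bM/\omega_j=\Pi^{\Delta\Gamma_j},\qquad
\bM/(\uf,\omega_j)=\pi^{\Delta\Gamma_j},\qquad \bar\bM=\pi^{S_p}.
\end{equation}
Under \eqref{M}, the inclusion of level $j$ in level $j'$ is multiplication by
$\omega_{j'}/\omega_j$.

\subsection{Evaluation at CM points}
The fixed point of $S$ in the upper half plane gives CM points $x(g)$, for
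$g\in G(\A_f)$, on all the curves $X_U$. They are defined over $K[\infty]$. We
normalize the isomorphism $S(\Q)\backslash S(\A_f)\simeq\Gal(K[\infty]/K)$ so that
Shimura's reciprocity law reads $t\cdot x(g)=x(tg)$. Let
\[
\ev_g:\Pi/\uf^m\to H^1(K[\infty],T/\uf^m)
\]
be evaluation at $x(g)$. Then $\ev_g(g'\varphi)=\ev_{gg'}(\varphi)$ for $g'\in G_p$,
and $t\cdot\ev_g=\ev_{tg}$ for $t\in S(\A_f)$.

Suppose that $g\in G(\A_f^p)$, and let $c$ be the conductor of $x(g)$ on $X_0(N)$.
It is prime to $p$. The map $\ev_g$ is $S_p$-equivariant, so on
$\Pi^{\Delta\Gamma_j}$ its values descend to $K[c]K_j$. Their restrictions to $L$
descend to $K_{j,p}$. Passing to the limit in $m$ and $j$, we get $\Lambda$-linear
maps
\[
y_g:\bM\to H^1(K[c],\bT),\qquad b_g:\bM\to\bH_p.
\]
We define $z=\Cor_{K[1]/K}\circ y_1$. Let $\Sigma\subset\Hom_\Lambda(\bM,\bH_p)$ be
the $\Lambda$-span of all the $b_g$, and let $\bar\Sigma$ be its image in
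$\Hom_\F(\bar\bM,\bar\bH_p)$. A Galois conjugate of $y_g$ is again an evaluation map,
so $\loc_p\circ z\in\Sigma$. By \eqref{M}, both $\bar\Sigma$ and $z\bmod\uf$ depend
only on $\rb$ and $K$.

\section{Selmer groups and Kolyvagin classes}
\subsection{Derivative classes}\label{der}
A \emph{Kolyvagin prime of depth $m$} is a prime $\ell\nmid NpD$ whose Frobenius in
$\Gal(K(T/\uf^m)/\Q)$ is conjugate to $\tau$. It is inert in $K$, and $\uf^m$ divides
$a_\ell$ and $\ell+1$. It splits completely in $K[c]/K$ whenever $\ell\nmid c$. The
letter $n$ denotes a squarefree product of such primes, of depth one unless otherwise
stated.

Choose a generator $\sigma_\ell$ of tame inertia at $\ell$, and a Frobenius element
$\phi_\ell\in G_{K_\ell}$ acting trivially on $K[\ell]$. The group $G_{K_\ell}$ acts
trivially on the torsion coefficient modules below. For a cohomology class $\kappa$
we put
\[
v_\ell(\kappa)=\kappa(\phi_\ell),\qquad\partial_\ell(\kappa)=\kappa(\sigma_\ell).
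\]
The class is \emph{unramified} at $\ell$ if $\partial_\ell\kappa=0$, and
\emph{transverse} if $v_\ell\kappa=0$.

Fix a prime $q\nmid Np$ that splits in $K$, with $q\not\equiv1\pmod p$. A
\emph{twisting datum} consists of an element $g\in G(\Q_q)$, with $x(g)$ of conductor
$c$, and a character $\psi:\Gal(K[c]/K)\to\cO^\times$ trivial on $S_p$. Note that
$[K[c]:K]$ is prime to $p$. Let $g_n$ be the product over $\ell\mid n$ of the
elements $\mathrm{diag}(\ell,1)\in G(\Q_\ell)$, and put
$D_n=\prod_{\ell\mid n}\sum_{i=1}^\ell i\sigma_\ell^i$. The group
$\Gal(K[cn\ell]/K[cn])$ permutes simply transitively the $\ell+1$ points of
$T_\ell\,x(gg_n)$. Hence
\begin{equation}\label{norm}
\Cor_{K[cn\ell]/K[cn]}\,y_{gg_{n\ell}}=a_\ell\,y_{gg_n}.
\end{equation}
As usual, if $n$ has depth $m$ then $D_ny_{gg_n}$ descends modulo $\uf^m$ to $K[c]$.
Twisting by $\psi$ and corestricting, we obtain
\[
z_n:\bM\to H^1(K,\bT/\uf^m\otimes\psi),\qquad
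\bar z_n:\bar\bM\to H^1(K,\rb\otimes\psi).
\]
The maps in (Kol) are those of the trivial datum $g=1$, $\psi=1$. The following
proposition is Kolyvagin's reciprocity law; compare \cite{Ne,Ho}.

\begin{prop}\label{rec}\hfill
\begin{enumerate}
\item The values of $z_n$ are unramified outside $pn$ and transverse at the primes
dividing $n$.
\item $\partial_\ell\circ z_{n\ell}=\pm F_\ell\circ v_\ell\circ z_n$, where $F_\ell$
is the Frobenius of $\Q_\ell$ acting on the factor $T$.
\item $\loc_p\circ\bar z_n\in\bar\Sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
Over $K[\infty]$, the map $\bar z_n$ is a linear combination of maps $\ev_{tgg_n}$
with $t\in S(\A_f^p)$. This gives (3). The classes are unramified outside $Npqn$,
because the torsors are defined on proper models over $\Z[1/Np]$. A prime dividing
$Nq$ is finitely decomposed in $K_\infty$, so all Iwasawa classes are unramified
there \cite[Appendix B.3]{Ru}.

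For the assertions at $\ell$, fix $\varphi\in\Pi^{\Delta\Gamma_j}$ and put
$K'=K[cn]K_j$. Let $y$ and $y_0$ be the $T$-valued classes
$tD_ny_{gg_{n\ell}}(\varphi)$ and $tD_ny_{gg_n}(\varphi)$, for any $t\in S(\A_f)$.
Write $F,\phi,\sigma$ for $F_\ell,\phi_\ell,\sigma_\ell$. The CM points are
supersingular at $\ell$, so each of the $\ell+1$ isogenies of degree $\ell$ reduces
to Frobenius. Therefore $y(\phi)\equiv Fy_0(\phi)$ modulo $(F^2-1)T$.

Let $C=\Gal(K'K[\ell]/K')$, which is cyclic of order $\ell+1$. By Shapiro's lemma
$y$ corresponds to a cocycle $Y$ on $G_{K'}$ with values in $T\otimes\cO[C]$. By
\eqref{norm} we may arrange that $\epsilon(Y)=a_\ell y_0$ as cocycles, where
$\epsilon$ is the augmentation. Modulo $\uf^m$, the cocycle $Y$ then takes values in
$T/\uf^m\otimes\mathfrak a$, where $\mathfrak a=\ker\epsilon$. Its image in
$T/\uf^m\otimes\mathfrak a/\mathfrak a^2\simeq T/\uf^m$ is, up to sign, the class
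$\kappa$ descended from $D_\ell y$.

Since $y$ is unramified at $\ell$, there is $w\in T\otimes\cO[C]$ with
\[
Y(\sigma)=(\sigma^{\pm1}-1)w,\qquad
Y(\phi)=Fy_0(\phi)\otimes\sum_{i=0}^\ell\sigma^i+(F^2-1)w.
\]
The second formula gives $\kappa(\phi)=0$, which is transversality. Applying
$\epsilon$ to it and using $F^2-a_\ell F+\ell=0$, we find
\[
(F^2-1)\epsilon(w)=(a_\ell-(\ell+1)F)\,y_0(\phi)=-\ell F^{-1}(F^2-1)\,y_0(\phi).
\]
By Deligne's bound $F^2-1$ is injective on $T$. So
$\kappa(\sigma)=\pm\epsilon(w)\equiv\pm Fy_0(\phi)\pmod{\uf^m}$. As $\varphi$, $j$
and $t$ are arbitrary, (2) follows.
\end{proof}

\subsection{Selmer groups}
Put $A=\rb\otimes\psi$. Let $\Sel(n)\subset H^1(K,A)$ be the group of classes that
are unramified outside $pn$ and transverse at $n$, with no condition at $p$. Let
$\Str(n)$ be the kernel of $\loc_p$ on $\Sel(n)$. We call $n$ a \emph{core vertex} if
$\Str(n)=0$.

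Conjugation by $\tau$ identifies the cohomology of $A$ with that of its Cartier dual
$\rb\otimes\psi^{-1}$. This gives local pairings whose sum vanishes on pairs of
global classes. The unramified and transverse conditions are self-dual
\cite[\S1.1]{Ho}, so $\Str(n)$ is the dual Selmer group of $\Sel(n)$.

\begin{lm}\label{dual}\hfill
\begin{enumerate}
\item $\dim\Sel(n)=\dim\Str(n)+2$. If $\psi^2=1$, both eigenspaces of $\tau$ on
$\Sel(n)$ are non-zero.
\item If $\ell\nmid n$ and $v_\ell:\Sel(n)\to A$ is surjective, then
$\Str(n\ell)=\ker(v_\ell|_{\Str(n)})$.
\item If moreover $n$ is a core vertex, then so is $n\ell$, the map
$\partial_\ell:\Sel(n\ell)\to A$ is bijective, and
$\bar\bH_p=\loc_p\Sel(n)\oplus\loc_p\Sel(n\ell)$.
\end{enumerate}
\end{lm}
\begin{proof}
In the Greenberg--Wiles formula, $p$ contributes $4$, the infinite place $-2$, and
the other places $0$. If $\psi^2=1$ then $\psi$ extends to $G_\Q$, and the formula
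over $\Q$ gives $2-1$ for each eigenspace. This proves (1).

Let $\kappa\in\Sel(n)+\Sel(n\ell)$ be trivial at $p$. When $\kappa$ is paired with
$\Sel(n)$, only $\ell$ contributes. As $v_\ell$ is surjective, we get
$\partial_\ell\kappa=0$, so $\kappa\in\Str(n)$. This gives (2).

In case (3), $v_\ell$ is bijective on $\Sel(n)$. So $\Sel(n)\cap\Sel(n\ell)=0$, and
this intersection is the kernel of $\partial_\ell$ on $\Sel(n\ell)$. By the previous
paragraph $\loc_p$ is injective on $\Sel(n)\oplus\Sel(n\ell)$. Now count dimensions.
\end{proof}

\subsection{Choice of Kolyvagin primes}
Consider the following conditions on a prime $\ell$. We give the first one degree
$1$ and the other two degree $2$.
\begin{enumerate}
\item[(a)] $v_\ell\kappa\ne0$, for a given non-zero $\kappa\in H^1(K,A)$.
\item[(b)] $v_\ell$ is surjective on $\Sel(n)$ and $v_\ell\kappa\neq0$, for a given
$n$ and a given non-zero $\kappa\in\Sel(n)$.
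\item[(c)] $\det(v_\ell e_1,v_\ell e_2)\not\equiv0\pmod{X^3}$, where $\psi=1$ and
$e_1,e_2\in H^1(K,\bT/\uf)$ are given classes that are independent modulo $X$.
\end{enumerate}

\begin{lm}\label{cheb}
Any list of such conditions of total degree at most $5$ is satisfied by infinitely
many Kolyvagin primes of any given depth $m$.
\end{lm}
\begin{proof}
Let $K'=K(T/\uf^m)K[c]K_1$. For $h\in G_{K'}$ put
$v_h(\kappa)=\kappa(h)+\kappa(\tau h\tau)$. A prime whose Frobenius is close to
$\tau h$ has depth $m$, and $v_\ell=v_h$ on the classes in question. These $v_h$
depend only on the image of $h$ in a finite $\F_p$-vector space. We show that each
condition is implied by the non-vanishing of a non-zero form on this space, of the
stated degree. This suffices by the Chebotarev theorem, because a non-zero form of
degree at most $p$ does not vanish at all $\F_p$-points.

The commutator subgroup of $\Gal(K'/K)$ contains an element acting as $-1$ on
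$T/\uf^m$, and this element is central. So restriction to $K'$ is injective on
$H^1(K,A)$. Let $\kappa_1,\dots,\kappa_d$ be independent classes. Since $A$ is
absolutely irreducible, the vectors $(\kappa_i(h))_i$ span $A^d$ over $\F$.

If $\psi^2\ne1$, then $A$ is not isomorphic to its conjugate. So the vectors
$(\kappa_i(h),\kappa_i(\tau h\tau))_i$ span $A^{2d}$, and the $(v_h\kappa_i)_i$ span
$A^d$. For (a) use a coordinate of $v_h\kappa$. For (b) use
$\det(v_h\kappa,v_h\kappa')$, with $\kappa'\in\Sel(n)$ independent of $\kappa$.

If $\psi^2=1$ and $\tau\kappa=\pm\kappa$, then $v_h\kappa=(1\pm\tau)\kappa(h)$. This
lies in the line $A^\pm$ and is not identically zero when $\kappa\ne0$. Decomposing a
general class into eigenvectors gives (a). For (b), pick a non-zero eigencomponent of
$\kappa$, and take $\kappa'\ne0$ in the opposite eigenspace of $\Sel(n)$.

For (c), work modulo $X^3$ and consider the matrices $a=(e_i(h))$ and
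$a'=(e_i(\tau h\tau))$. As $\rb$ is tame at $p$, some element of wild inertia acts on
$\bT/\uf$ by $\gamma$. Conjugating $h$ by its $i$-th power replaces $a+a'$ by
$\gamma^ia+\gamma^{-i}a'$. If the determinants vanish for $i=0,1,2$, then
$(\gamma^2-1)(\gamma^4-1)\det a=0$, so $\det a\equiv0\pmod X$. This fails for some
$h$ by the second paragraph. Hence one of the three coefficients of
$\det(v_he_1,v_he_2)$ is a non-zero quadratic form.
\end{proof}

\subsection{Ihara's theorem and a lower bound}
\begin{lm}\label{ihara}
For every non-zero $\varphi\in\bar\bM$ there is a twisting datum with
$\bar z_1(\varphi)\neq0$.
\end{lm}
\begin{proof}
Pull $\varphi$ back to a curve $X(Np^a)$ of full level. The geometric components are
conjugate over $\Q$, so $\varphi$ is non-trivial on each. Choose a Kolyvagin prime
$\ell\equiv-1\pmod{Np^a}$. Let $C$ be the component of the fibre at $\ell$ to which a
lift of $x(1)$ reduces. The curve $C$ and its supersingular points are defined over
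$\F_{\ell^2}$, and $\varphi$ gives a non-zero homomorphism $\pi_1(C)\to\rb$.

Ihara's theorem \cite{Ih} states that $C$ has no non-trivial connected \'etale cover
over $\F_{\ell^2}$ in which all supersingular points split completely. So $\varphi$
has a non-zero value at some supersingular point of $C$. By strong approximation for
the quaternion algebra ramified at $\ell$ and $\infty$, this point is the reduction of
$x(g)$ for some $g\in\SL_2(\Q_q)$. Thus $\ev_g(\varphi)\ne0$. This class descends to
$K[c]$ and is fixed by $S_p$. Since $p\nmid[K[c]:K]$, one of its character components
is non-zero.
\end{proof}

\begin{prop}\label{lower}
For every non-zero $\varphi\in\bar\bM$ there are a twisting datum and core vertices
$n$ and $n\ell$ as in Lemma \ref{dual}(3), such that $\bar z_n(\varphi)$ and
$\bar z_{n\ell}(\varphi)$ are non-zero. In particular $\dim\bar\Sigma\varphi\ge2$.
\end{prop}
\begin{proof}
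Take the datum of Lemma \ref{ihara}. Among the $n$ with $\bar z_n(\varphi)\ne0$,
choose one with $\dim\Str(n)$ minimal. Choose $\ell$ satisfying (b) for
$\bar z_n(\varphi)$, and also (a) for a non-zero class of $\Str(n)$ if there is one.
Then $\bar z_{n\ell}(\varphi)\ne0$ by Proposition \ref{rec}(2). By Lemma
\ref{dual}(2) and minimality, $\Str(n)=0$. By Lemma \ref{dual}(3) the two classes have
independent localizations at $p$, and these lie in $\bar\Sigma\varphi$ by Proposition
\ref{rec}(3).
\end{proof}

\section{Local Iwasawa cohomology}
\subsection{A congruent form of small slope}
Let $\pi(\nu,\nu^{-1})$ be a normalized principal series of $G_p$. We call the
valuations of $p^{1/2}\nu(p)^{\pm1}$ its \emph{slopes}. Their sum is $1$.

\begin{lm}\label{slope}
There is a newform $f_0\in S_2(\Gamma_0(Np^{s_0}))$ with residual representation
$\rb$, such that $\pi_{f_0,p}$ is a principal series with a slope $h<1/2$.
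\end{lm}
\begin{proof}
For $a\ge2$ let $\varepsilon_a$ be a Dirichlet character of conductor $p^a$ and order
$p^{a-1}$, and put $d_a=\dim S_2(\Gamma_0(Np^a),\varepsilon_a)_\m$. Then
$2d_a=\dim H^1(\Gamma_0(N),\F[\mathbf P^1(\Z/p^a)])_\m$. The functor
$H^1(\Gamma_0(N),-)_\m$ is exact, and it is non-zero on some irreducible
representation of $\PGL_2(\F_p)$ because $\pi\ne0$. Every principal series of
$\PGL_2(\F_p)$ occurs $(p^{a-1}-1)/(p-1)$ times or more in a filtration of
$\F[\mathbf P^1(\Z/p^a)]$. Hence $d_a\to\infty$.

The eigenforms in these spaces are principal series at $p$. Twisting by
$\varepsilon_a^{-1/2}$ makes the character trivial and changes neither $\rb$ nor the
slopes. So it suffices to show that the slopes of $U_p$ are not all equal to $1/2$.

Suppose that they are. Let $\sum c_i(w)t^i$ be the Fredholm series of $U_p$ on the
$\rb$-part of the overconvergent forms of tame level $\Gamma_0(N)$, over the weight
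disc containing $2$. It is entire in $t$, and $c_i\in\cO[[w]]$ \cite{Col1,CM}. At the
weight $w_a=(2,\varepsilon_a)$, forms of slope less than $1$ are classical
\cite{Col2}. So $\ord_pc_i(w_a)\ge i/2$ for all $i$, with equality for $i=d_a$. Since
$\ord_pw_a\to0$, the inequality shows that $p^{i/2}$ divides $c_i$. The equality then
shows that $c_{d_a}$ is $p^{d_a/2}$ times a unit. As $d_a\to\infty$, the series is
not entire, a contradiction.
\end{proof}

Until the end of \S\ref{upper} we take $f=f_0$, and we view $\pi_{f_0,p}$ inside
$\Pi[1/p]$. By \eqref{kum}, every $b\in\Sigma$ sends $\pi_{f_0,p}^{\Delta\Gamma_j}$
into the Bloch--Kato subspace $H^1_f(K_{j,p},T[1/p])$. This subspace is its own
annihilator under the Tate pairing.

\subsection{Isotropy}
Let $\langle\,,\rangle:\bH_p\times\bH_p\to\Lambda$ be the Iwasawa-theoretic Tate
pairing. It is perfect, linear in the first variable and $\iota$-linear in the
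second. Let $J\in G_p$ be an element that acts on $S_p$ by inversion. It induces an
$\iota$-linear automorphism of $\bM$.

\begin{prop}\label{isotropy}
We have $\langle b\varphi,b'J\varphi\rangle=0$ for all $b,b'\in\Sigma$ and
$\varphi\in\bM$.
\end{prop}
\begin{proof}
The expression is a quadratic form $Q$ on $\bM$ with values in $\Lambda$.

The group $S_p$ acts simply transitively on $\mathbf P^1(\Q_p)$. So restriction
identifies the induced model of $\pi_{f_0,p}$ with the locally constant functions on
$S_p$. For large $j$, the characteristic function of $\Gamma_j$ is that of a ball
$p^{j+j_0}\Z_p$ in the lower unipotent subgroup. Hence
\[
\mathrm{diag}(p^{-1},1)\cdot\mathbf 1_{\Gamma_j}
=p^{1/2}\nu(p)^{-1}\,\mathbf 1_{\Gamma_{j+1}}.
\]
After exchanging $\nu$ and $\nu^{-1}$ if necessary, the scalar has valuation $h$. The
norm defined by $\Pi$ is $G_p$-invariant, so $e_j=\mathbf 1_{\Delta\Gamma_j}$ has
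norm $O(p^{hj})$.

The $e_j$ are compatible under traces. Let $\cH$ be the ring of analytic functions on
the open unit disc. By the theorem of Amice--V\'elu and Vishik \cite[\S1.2]{PR94},
there is $e\in\bM\otimes_\Lambda\cH$ of growth $O(\log^h)$ with
$e\equiv e_j\pmod{\omega_j}$ for all $j$. Since $e_j$ and $Je_j$ lie in
$\pi_{f_0,p}$, the function $Q(e)$ is divisible by every $\omega_j$. It has growth
$O(\log^{2h})$ with $2h<1$. So $Q(e)=0$.

Suppose that $Q\ne0$. Choose a basis of $\bM$ in which $Q=q_0x^2+q_1xy+q_2y^2$ with
$q_0q_2\ne0$. By \cite{La}, $\cH$ is a B\'ezout domain, and its elements with finitely
many zeros are bounded. Write $e$ as a multiple of a vector $(x_0,y_0)$ with coprime
entries. Then $Q(x_0,y_0)=0$ gives $x_0\mid q_2$ and $y_0\mid q_0$. So $x_0$ and
$y_0$ are bounded. Hence there is a linear form $\lambda:\bM\to\Lambda$, non-zero
modulo $\uf$, with $\lambda(e)=0$.

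The vector $e_j$ generates $\pi_{f_0,p}^{\Delta\Gamma_j}$, so $\lambda\bmod\omega_j$
kills this space for all $j$. On the other hand $\pi_{f_0,p}\cap\Pi$ surjects onto
$\pi$, because $\pi$ is irreducible. The same is true of the $\Delta$-invariants. By
\eqref{M} we get $\lambda\equiv0\pmod\uf$, a contradiction.
\end{proof}

\subsection{The upper bound}\label{upper}
\begin{prop}\label{rank}
For $f=f_0$, the module $\Sigma$ has rank two.
\end{prop}
\begin{proof}
We first show that $W=\sum_{b\in\Sigma}b(\bM)$ has no non-zero orthogonal vector in
$\bH_p$. Let $\chi$ be a finite order character of $\Gamma$. The specialization of
$\bM$ at $\chi$ contains a non-zero vector $\varphi_\chi$ of $\pi_{f_0,p}$, which we
scale to be primitive. Proposition \ref{lower}, applied to its reduction, shows that
the $b\varphi_\chi$ span a space of dimension at least two. They lie in the
$\chi$-part of $H^1_f$, which has dimension $[K_p:\Q_p]=2$, so they span it. It
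follows that a vector $y$ orthogonal to $W$ lies in
$\varprojlim H^1_f(K_{j,p},T)$.

We now use the theorem of Coates and Greenberg \cite[Proposition 4.3]{CG}. For an
abelian variety $B$ and a deeply ramified extension such as $K_{\infty,p}$, it states
that the Kummer image in $H^1(K_{\infty,p},B[p^\infty])$ is the image of
$H^1(K_{\infty,p},C)$. Here $C$ is the smallest divisible Galois submodule such that
inertia acts on $B[p^\infty]/C$ through a finite quotient. Take for $B$ the abelian
variety of $f_0$. As $T[1/p]$ is irreducible over $\Q_p$ and infinitely ramified, $C$
contains the part of $B[p^\infty]$ corresponding to $T$. So the Kummer image is all of
$H^1(K_{\infty,p},T[1/p]/T)$. By duality $y=0$.

Extend scalars to $\Frac\Lambda$. By Proposition \ref{isotropy} there is a
sesquilinear form $\theta$ on $\Sigma$ with
\[
\langle b\varphi,b'J\varphi'\rangle=\theta(b,b')\det(\varphi,\varphi').
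\]
The map $\Sigma\otimes\bM\to\bH_p$ is now surjective. So the pull-back of the Tate
pairing has rank $4$, and $\theta$ has rank $2$. If $\theta(b,\cdot)=0$, then $b(\bM)$
is orthogonal to $W$, so $b=0$. Thus $\theta$ is non-degenerate and $\Sigma$ has rank
two.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
\begin{thm}\label{loc2}
The space $\bar\Sigma$ has dimension two, and
$\bar\Sigma\otimes\bar\bM\to\bar\bH_p$ is an isomorphism. In particular every non-zero
element of $\bar\Sigma$ is injective.
\end{thm}
\begin{proof}
Take $f=f_0$. The saturation of $\Sigma$ in $\Hom(\bM,\bH_p)$ is reflexive of rank
two. It is therefore free, and $\dim\bar\Sigma\le2$. By Proposition \ref{lower}, the
dimension is exactly two, and evaluation at any $\varphi\ne0$ is injective on
$\bar\Sigma$. This says that non-zero elements of $\bar\Sigma$ are injective. In
particular the maps $\bar z_n$ and $\bar z_{n\ell}$ of Proposition \ref{lower} are
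bijections onto $\Sel(n)$ and $\Sel(n\ell)$. By Lemma \ref{dual}(3) the map
$\bar\Sigma\otimes\bar\bM\to\bar\bH_p$ is surjective, hence bijective.
\end{proof}

Choose two of the maps $b_g$, say $b_1$ and $b_2$, whose reductions form a basis of
$\bar\Sigma$. For every $f$, Nakayama's lemma shows that $(b_1,b_2)$ is an
isomorphism. This proves Theorem \ref{local}. By Proposition \ref{rank} we also have
\begin{equation}\label{span}
\Sigma=\Lambda b_1\oplus\Lambda b_2\qquad\text{when }f=f_0.
\end{equation}

\section{The $\mu$-invariant}
\subsection{Supersingular branches}
Let $\cG_0$ be the finite group $\Gal(K[p^\infty]/K_\infty)$. Let $\cG_1$ be the
subgroup of elements represented by ideles with trivial $p$-component. Let $D'$ be
the prime-to-$p$ part of $|D|$. The torsion in $S(\A_f^p)$ modulo units is generated
by the uniformizers at ramified primes. So $\cG_1$ consists of the products $s_d$ of
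these uniformizers, for $d\mid D'$ squarefree. Let $t_1=1,t_2,\dots,t_r$ be ideles
representing $\cG_0/\cG_1$.

Let $I\subset\GL_2(\Z_p)$ be the pro-$p$ Iwahori subgroup. Let $X'$ be the modular
curve for $\GL_2$ of level $I$ at $p$ and full level $3ND'$ elsewhere. Let $\bar E$ be
the reduction at $p$ of the elliptic curve underlying $x(1)$. It is supersingular. Let
$\cM$ be the Rapoport--Zink space of $\bar E[p^\infty]$ with level $I$. We base change
$X_I$, $X'$ and $\cM$ to $R=W(\bar\F_p)[\mu_p]$ and normalize. By
\cite[Chapter 13]{KM} they are then semistable, with Igusa curves or their quotients
as special components, and $X'$ and $\cM$ are regular. A connected component of $\cM$
has the form
\[
\mathrm{Spf}\,R[[w,w']]/(ww'-\uf_R),
\]
where $\uf_R$ is a uniformizer of $R$. On the branch $w'=0$, along which the marked
subgroup is the canonical one, the Lubin--Tate parameter is $w^{p-1}$ times a unit.

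Supersingular uniformization gives maps $\iota_i:\cM\to X'$ and points $m_g$ of $\cM$,
for $g\in\GL_2(\Q_p)$, with $\iota_i(m_g)=x(t_ig)$. The map $\iota_i$ composes the
rigidification with $t_{i,p}\in K_p^\times\subset\End^0(\bar E[p^\infty])$, and it
uses $t_i^p$ as the level structure away from $p$.

We need points $m_g$ approaching a branch. For each large even $n$ there is a point
$m_n$ of this form that is a quasi-canonical lifting of level $n$, with
rigidification of height zero and with the canonical subgroup marked. By Gross
\cite{Gr}, its Lubin--Tate parameter is a uniformizer of the ring class field of
conductor $p^n$ over the completed maximal unramified extension of $K_p$. The level
structure and $\mu_p$ are defined over the unique extension $L_n$ of degree $p-1$ of
that field. Therefore
\begin{equation}\label{unif}
w(m_n)\text{ is a uniformizer of }L_n,\qquad [L_n:\Frac R]\to\infty.
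\end{equation}
After passing to a subsequence, all the $m_n$ lie on one component of $\cM$. Let $\xi$
be its branch $w'=0$. Let $E_i$ be the elliptic curve over $\bar\F_p[[w]]$ defined by
$\iota_i\circ\xi$. All the $E_i$ have the same $p$-divisible group $\mathbf X$.

\begin{lm}\label{indep}
The invariants $j_i=j(E_i)$ are algebraically independent over $\bar\F_p$.
\end{lm}
\begin{proof}
Each $j_i$ is transcendental. Suppose that $E_i$ and $E_{i'}$ are isogenous over a
finite extension of $\bar\F_p((w))$. The isogeny extends to the valuation ring and
induces an element of $\End^0(\mathbf X)$. This algebra embeds in $\Q_p\times\Q_p$ via
the generic fibre and in a division algebra via the special fibre, so it is $\Q_p$. On
the special fibre we thus get an element of $\End^0(\bar E)$ lying in
$\Q_p^\times t_{i',p}t_{i,p}^{-1}$. It commutes with $K$, so it lies in $K$. Hence
$t_{i'}t_i^{-1}\in\cG_1$ and $i=i'$.

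Choose models of the $E_i$, up to twist, over $\bar\F_p(j_1,\dots,j_r)$, and consider
the Lie algebra of their joint $q$-adic monodromy. It surjects onto each factor
$\mathfrak{sl}_2$ by Igusa's theorem. If its projection to two factors were proper, it
would be the graph of an inner automorphism. The two rational Tate modules would then
be geometrically isomorphic over a finite extension. Comparing determinants, they
would be isomorphic over a finitely generated field. By Zarhin's isogeny theorem
\cite{Za} this contradicts the first paragraph. By Goursat's lemma the monodromy is
therefore open in $\SL_2(\Z_q)^r$.

Choose $\beta\in\cO_K$ with $\beta\equiv1\pmod p$ generating a positive power of a
prime above $q$. Its action on $\cM$ preserves $\xi$ and commutes with the $t_{i,p}$.
So it induces an automorphism $\beta^*$ of $\bar\F_p[[w]]$, such that
$(\beta^*)^aE_i$ is the quotient of $E_i$ by a cyclic subgroup of order
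$(\beta\bar\beta)^a$.

Let $P$ be a polynomial over $\bar\F_p$ vanishing at $(j_i)_i$. It vanishes at
$((\beta^*)^aj_i)_i$ and at all conjugates of this point over
$\bar\F_p(j_1,\dots,j_r)$. By openness, these conjugates contain a product of $r$ sets
whose sizes tend to infinity with $a$. Hence $P=0$.
\end{proof}

\subsection{Non-vanishing modulo $\uf$}
\begin{prop}\label{nonvan}
The map $\loc_p\circ z$ is non-zero modulo $\uf$.
\end{prop}
\begin{proof}
Suppose that it is zero. By \eqref{M}, and after averaging over $\Delta$,
\begin{equation}\label{zero}
\sum_{t\in\cG_0}\ev_{tg}(\varphi)=0\text{ in }H^1(L,\rb)\qquad
\text{for all }\varphi\in\pi,\ g\in G_p.
\end{equation}

\emph{Step 1: a differential.} Choose $\varphi\ne0$ in $\pi^I$. Let $B$ be the largest
quotient of $J_I$, with connected kernel, that has good reduction over $R$. The kernel
has potentially toric reduction at $p$. By (Irr), $J_I$ and $B$ thus have the same
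$\m$-divisible group. So $\varphi$ factors through $\mathrm{Ta}_pB$, and it defines a
Hecke equivariant isogeny $B'\to B$ whose kernel is a non-zero $\F_p[G_\Q]$-summand
of $\rb$.

This kernel is ramified over $\Frac R$, so the isogeny is inseparable on the special
fibre. Let $\omega\ne0$ be an invariant differential on the special fibre of $B$ that
pulls back to zero on $B'$. It lies in the $\m$-primary part. By Tate's theorem, the
$\m$-divisible group of the special fibre of $B$ is that of the Jacobian of the
normalized special fibre of $X_I$. Hence $\jmath^*\omega\ne0$ on that curve.

\emph{Step 2: the genus sum.} Right translation by $s_d$ defines a map
$[s_d]:X'\to X_I$. Put $\alpha=\sum_d\jmath\circ[s_d]:X'\to B$. This map extends to
the regular model, because the special fibre of $B$ contains no rational curve.

Choose a cusp of the special fibre of $X_I$ at which $\jmath^*\omega$, viewed as a
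logarithmic differential, has the least order of vanishing. This order is finite and
positive. The normalizer of $I$ permutes the components transitively. So, after
translating $\varphi$ and $\omega$, we may assume that the cusp lies below the Igusa
component $C$ of $X'$ that contains $\iota_1\circ\xi$.

Above it, choose a cusp of $C$ at which each $[s_d]$ is the quotient of the Tate curve
by $\mu_d$. There the ramification index of $[s_d]$ is prime to $p$, and it is $d$
times that of $[s_1]$. So the term $d=1$ in $\alpha^*\omega$ has strictly smaller
order than all the others, and $\alpha^*\omega\ne0$ on $C$.

\emph{Step 3: independence.} Let $\eta$ be the differential on the Igusa curves that
is the Kodaira--Spencer image of the square of the tautological form of weight one. It
has simple poles at the cusps. Put $u=\alpha^*\omega/\eta$. On $C$ this function is
non-zero and vanishes at the cusps, so it is not constant.

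Up to a factor in $\F_p^\times$ coming from the polarization, $(\iota_i\xi)^*\eta$
depends only on $\mathbf X$ with its level structure. Hence the point
$P=\sum_i\alpha\circ\iota_i\circ\xi\in B(\bar\F_p[[w]])$ satisfies
\[
P^*\omega=\Big(\sum_ic_i\,u(\iota_i\xi)\Big)(\iota_1\xi)^*\eta,\qquad
c_i\in\F_p^\times.
\]
The $i$-th term in the sum is algebraic over $\bar\F_p(j_i)$, and the first term is
transcendental over $\bar\F_p$. By Lemma \ref{indep}, $P^*\omega\ne0$.

\emph{Step 4: specialization.} Write $m_n=m_g$ and put
\[
P_n=\sum_i\alpha(\iota_i(m_n))=\sum_{t\in\cG_0}\jmath(x(tg)).
\]
By \eqref{kum} and \eqref{zero}, the fibre of $B'\to B$ above $P_n$ is a trivial torsor
over $L$. As $H^0(L,\rb)=0$, it is already trivial over $K_p(P_n)\subset L_n$. So $P_n$
lifts to $B'(\cO_{L_n})$.

Put $e=[L_n:\Frac R]$. By \eqref{unif} we have
$\cO_{L_n}/w'(m_n)=\bar\F_p[w]/w^{e-1}$, and $P_n$ agrees with $P$ over this ring.
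Since $\omega$ pulls back to zero on $B'$, we get $P^*\omega\equiv0\pmod{w^{e-2}}$.
Letting $n\to\infty$ contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
The assertion depends only on $\rb$, so we may take $f=f_0$. By \eqref{span},
$\loc_p\circ z=\lambda_1b_1+\lambda_2b_2$ with $\lambda_i\in\Lambda$. By Proposition
\ref{nonvan}, one of the $\lambda_i$ is non-zero modulo $\uf$. Now apply Theorem
\ref{local}.
\end{proof}

\section{Euler system argument}
In this section $f$ is arbitrary again, and the twisting datum is trivial.

\subsection{Rigidity modulo the maximal ideal}
\begin{prop}\label{rigid}
If (Kol) holds, then $\bar z_n:\bar\bM\to\Sel(n)$ is bijective for every core vertex
$n$.
\end{prop}
\begin{proof}
At a core vertex, $\bar z_n$ is either zero or bijective, by Proposition \ref{rec}(3)
and Theorem \ref{loc2}. Suppose that there is a pair $(n,n')$ with $n$ a core vertex,
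$\bar z_n=0$ and $\bar z_{n'}\ne0$. Call the number of primes dividing exactly one of
$n,n'$ the \emph{distance} of the pair. Choose a pair of minimal distance and, among
these, one with $\dim\Str(n')$ minimal.

Suppose that $v_{\ell'}$ is surjective on $\Sel(n)$ and on $\Sel(n')$, and non-zero on
the image of $\bar z_{n'}$. By Proposition \ref{rec}(2) and Lemma \ref{dual}(3),
$(n\ell',n'\ell')$ is then another such pair, of the same distance. These conditions
on $\ell'$ have degree $4$, so Lemma \ref{cheb} allows one more condition of type (a).
Using it for a class in $\Str(n')$ shows, by minimality, that $n'$ is a core vertex.

Let $\ell$ divide exactly one of $n,n'$. If $\loc_\ell\circ\bar z_{n'}\ne0$, then
$\bar z_{n'\ell}\neq0$ or $\bar z_{n'/\ell}\ne0$ by Proposition \ref{rec}(2), and the
distance drops. So $\Sel(n')$, which is the image of $\bar z_{n'}$, is locally trivial
at $\ell$. By duality there is a non-zero class $\kappa$ that satisfies the conditions
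of $\Str(n')$ away from $\ell$.

Choose $\ell'$ as above with $v_{\ell'}\kappa\ne0$. The previous paragraph applies to
$(n\ell',n'\ell')$, so $\Sel(n'\ell')$ is locally trivial at $\ell$. When $\kappa$ is
paired with $\Sel(n'\ell')$, only $\ell'$ contributes. Since $\partial_{\ell'}$ is
surjective on $\Sel(n'\ell')$, we get $v_{\ell'}\kappa=0$. This is a contradiction.
\end{proof}

\subsection{The determinant induction}
Since $H^0(K,\rb)=0$, the cohomology of $\bT$ is computed, compatibly with base change,
by a complex $\Lambda^{a+2}\to\Lambda^a$ in degrees $1$ and $2$. Let $\mathcal I$ be
the ideal generated by the $2\times2$ minors of $z:\bM\to\bH^1\subset\Lambda^{a+2}$.

\begin{thm}\label{fitt}
There is $u\in\Lambda$ with $\mathcal I=u\cdot\Fitt_\Lambda(\bH^2)$, such that $u$ is a
unit if and only if (Kol) holds.
\end{thm}

We use the following identity, which holds over any commutative ring.

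\begin{lm}\label{plucker}
Let $\Phi$ be an $a\times(a+2)$ matrix and $Z$ an $(a+2)\times2$ matrix with
$\Phi Z=0$. For all $2\times(a+2)$ matrices $P$ and $P'$,
\[
\det(PZ)\det\binom{P'}{\Phi}=\det(P'Z)\det\binom{P}{\Phi}.
\]
\end{lm}
\begin{proof}
A column operation transforms
$\left(\begin{smallmatrix}\Phi&0\\P&0\\P'&P'Z\end{smallmatrix}\right)$ into
$\left(\begin{smallmatrix}\Phi&0\\P&-PZ\\P'&0\end{smallmatrix}\right)$. Compare the
determinants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fitt}]
Fix $m\ge1$.

\emph{Step 1: a path to a core vertex.} The module $H^1(G_{K,Npn},\bT/\uf)$ is free
over $\F[[X]]$, and its quotient by $X$ embeds in $H^1(K,\rb)$. Suppose that
$z_n\bmod\uf$ is injective. Let $\beta(n)$ be the colength of its image in the
saturation of that image. By Theorem \ref{main}(1), $\beta(1)$ is defined.

If $n$ is not a core vertex, choose a prime $\ell$ of depth $m$ satisfying (b) for a
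non-zero class in $\Str(n)$, and (c) for a basis of the saturation. Then
$\dim\Str(n\ell)<\dim\Str(n)$, and $\det(v_\ell\circ z_n)\bmod\uf$ has $X$-adic order
at most $\beta(n)+2$. By Proposition \ref{rec}(2), $z_{n\ell}\bmod\uf$ is injective
and $\beta(n\ell)\le\beta(n)+2$.

Starting from $n_0=1$, we obtain $n_i=\ell_1\cdots\ell_i$ for $i\le r$, with $n_r$ a
core vertex and $r\le\dim\Str(1)$. Put $\Theta_i=\det(v_{\ell_i}\circ z_{n_{i-1}})$.
The $X$-adic order of $\Theta_1\cdots\Theta_r\bmod\uf$ is bounded independently of $m$.

\emph{Step 2: freeness.} Let $\Lambda_m=\Lambda/(\uf^m,X^m)$, a self-injective Artinian
ring. Put $\mathcal S=H^1(G_{K,Npn_r},\bT\otimes\Lambda_m)$. Write
$v_i,\partial_i:\mathcal S\to\Lambda_m^2$ for the maps at $\ell_i$, and let
$\mathcal S_0=\bigcap_i\ker v_i$.

The representation $\rb$ has no invariants over $K$ or $K_p$, and the local actions at
the $\ell_i$ are trivial. So the socles of $\mathcal S_0$ and of its dual Selmer group
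are $\Sel(n_r)$ and $\Str(n_r)=0$. The Greenberg--Wiles formula gives
$|\mathcal S_0|=|\Lambda_m|^2$. As its socle has dimension two, $\mathcal S_0$ embeds in
$\Lambda_m^2$, so it is free of rank two.

By Poitou--Tate duality, $(v_i)_i$ is surjective, so $\mathcal S$ is free of rank
$2r+2$. The same duality shows that the cokernel of
$(\partial_i)_i:\mathcal S\to\Lambda_m^{2r}$ is $\bH^2\otimes\Lambda_m$.

\emph{Step 3: descent.} For a linear map $P:\mathcal S\to\Lambda_m^2$ and $0\le i\le r$
put
\[
\zeta_i(P)=\det(P\circ z_{n_i}),\qquad
\delta_i(P)=\det(P,v_1,\dots,v_i,\partial_{i+1},\dots,\partial_r).
\]
By Step 2, $\zeta_r=u_m\delta_r$, where $u_m$ is a unit times the determinant of
$z_{n_r}:\bM\otimes\Lambda_m\to\mathcal S_0$. By Proposition \ref{rigid}, $u_m$ is a
unit if and only if (Kol) holds. We have the relations
\begin{gather*}
\zeta_i(\partial_i)=-\zeta_{i-1}(v_i)=-\Theta_i,\qquad
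\delta_i(\partial_i)=\delta_{i-1}(v_i),\\
\Theta_i\,\delta_{i-1}=\delta_{i-1}(v_i)\,\zeta_{i-1}.
\end{gather*}
The first is Proposition \ref{rec}(2), since $\det F_\ell\equiv-1$. The second is an
exchange of two blocks of rows. The third is Lemma \ref{plucker}.

Suppose that $c\zeta_i=cu\delta_i$ for some $c,u\in\Lambda_m$. Evaluating at
$\partial_i$ gives $c\Theta_i=-cu\,\delta_{i-1}(v_i)$. Multiplying the third relation
by $-cu$ then gives
\[
(c\Theta_i)\,\zeta_{i-1}=(c\Theta_i)(-u)\,\delta_{i-1}.
\]
By induction $c_m\zeta_0=\pm c_mu_m\delta_0$, where $c_m=\Theta_1\cdots\Theta_r$.

The values of $\delta_0$ generate $\Fitt_\Lambda(\bH^2)\Lambda_m$, by Step 2. The values
of $\zeta_0$ generate $\mathcal I\Lambda_m$. Indeed, by self-injectivity every linear
form on $H^1(G_{K,Np},\bT\otimes\Lambda_m)$ extends both to $\mathcal S$ and to
$\Lambda_m^{a+2}$. Therefore
\[
c_m\,\mathcal I\Lambda_m=c_mu_m\Fitt_\Lambda(\bH^2)\Lambda_m.
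\]

\emph{Step 4: the limit.} Lift $c_m$ and $u_m$ to the compact ring $\Lambda$, and pass
to a subsequence along which they converge to $c$ and $u$. Ideals of $\Lambda$ are
closed, so $c\,\mathcal I=cu\Fitt_\Lambda(\bH^2)$. The bound in Step 1 gives $c\ne0$,
and we may cancel it. Finally, $u$ is a unit if and only if the $u_m$ are.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
By part (1), $\mathcal I\not\subset\uf\Lambda$. So
$\Fitt_\Lambda(\bH^2)\not\subset\uf\Lambda$, which means that $\bH^2$ is torsion with
$\mu=0$. The kernel $\bH^1$ of $\Lambda^{a+2}\to\Lambda^a$ is then reflexive of rank
two, hence free. This proves (2).

At a prime of height one, $\bH^1$ is a direct summand of $\Lambda^{a+2}$. So
$\mathcal I$ is generated there by the determinant of $z:\bM\to\bH^1$. Theorem
\ref{fitt} now gives
\[
\chr_\Lambda(\bH^1/z(\bM))=u\cdot\chr_\Lambda(\bH^2),
\]
which proves (3) and (4).\qed

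\section{Some arithmetic consequences}
\subsection{Heegner cycles}
\begin{proof}[Proof of Corollary \ref{mazur}]
By Theorem \ref{main}(1), some $2\times2$ minor of $\loc_p\circ z$ is non-zero. It has
finitely many zeros. At every other $\chi$, the map $\loc_p\circ z$ is injective on the
$\chi$-eigenspace of $\Pi^\Delta[1/p]$.

It remains to recognize the Heegner classes. Let $v_0$ span the $S_p$-fixed line in
$\Sym^{k-2}\otimes\det^{1-k/2}$. At a CM point, $v_0$ is a multiple of the class of the
CM cycle in the fibre of the Kuga--Sato variety. A vector $\varphi\in\pi_{f,p}$ defines
an extension of the local system $\Sym^{k-2}\otimes\det^{1-k/2}$ by $T[1/p]$ on a
modular curve. The value of $v_0\otimes\varphi\in\Pi[1/p]$ at a CM point is the fibre
of this extension, pulled back along $v_0$. This is the extension that defines the
$\varphi$-component of the Abel--Jacobi image of the Heegner cycle \cite{Ne,JLZ}.

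If $\varphi$ is a non-zero $\chi$-eigenvector, so is $v_0\otimes\varphi$, and the first
assertion follows. If $s=0$, the cycle of conductor $p^n$ corresponds to the spherical
vector at a vertex at distance $n$. Its $\chi$-component is non-zero when $\chi$ has
conductor $p^n$ \cite[Proposition 2.3]{GP}.
\end{proof}

\subsection{Level raising and the equality}
\begin{proof}[Proof of Theorem \ref{equality}]
By Theorem \ref{main}(4) it suffices to verify (Kol). Let $\varphi\in\pi$ be the
pull-back of the torsor $p:E\to E$ under an optimal modular parametrization. By
\eqref{kum}, $\bar z_n(\sum_{\delta\in\Delta}\delta\varphi)$ is a unit multiple of
Kolyvagin's class $c(n)\in H^1(K,E[p])$ \cite{Ko}. In case (2) we have $c(1)\ne0$, and
we are done.

In case (1) we use the admissible primes of Bertolini--Darmon \cite{BD}. These are the
primes $q\nmid Np$, inert in $K$, with $q^2\not\equiv1$ and $a_q\equiv\pm(q+1)$ modulo
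$p$. For a product $m$ of an even number of them, Heegner points on the Shimura curve
of discriminant $m$ give classes $c(n,m)\in H^1(K,E[p])$ with $c(n,1)=c(n)$. We use
three known facts, none of which requires $p$ to be ordinary.
\begin{enumerate}
\item[(i)] The class $c(n,m)$ lies in the self-dual Selmer group that is transverse at
$n$, ordinary at $m$, and given by the Kummer condition elsewhere. It is an eigenvector
for $\tau$, with a sign that alternates with the number of primes dividing $n$.
Moreover $\partial_\ell c(n\ell,m)\ne0$ if and only if $v_\ell c(n,m)\neq0$
\cite{Zh}.
\item[(ii)] $\loc_{q'}c(n,mqq')\ne0$ if and only if $\loc_qc(n,m)\ne0$. This combines
the two reciprocity laws of \cite{BD}; see \cite[Theorem 4.3]{Zh}. It applies because
$N$ is squarefree and $\rb$ ramifies at every prime dividing $N$.
\item[(iii)] $c(1,m)\ne0$ for some $m$. Indeed, our hypotheses imply
\cite[Hypothesis 1.1]{BLV}. Under that hypothesis, the proof of \cite[Theorem A]{BLV}
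produces a form, obtained by raising the level at an odd number of admissible primes,
whose Gross period over $K$ is non-zero modulo $p$. The first reciprocity law of
\cite{BD} at one more admissible prime then gives a non-zero class.
\end{enumerate}

Choose $m$ with the fewest prime factors such that $c(n,m)\ne0$ for some $n$. Suppose
that $m\ne1$, and let $q\ne q'$ divide $m$. Complex conjugation acts on the plane
$H^1(K_{q'},E[p])$ by a single sign $\varepsilon$. By (i) and Lemma \ref{cheb} we can
add a prime to $n$ and keep $c(n,m)\ne0$. So we may assume that $c(n,m)$ has sign
$-\varepsilon$.

Relax the Selmer group in (i) at $q'$. By self-duality its image in $H^1(K_{q'},E[p])$
is a line, so it contains a non-zero class $\kappa$ of sign $\varepsilon$. Choose
$\ell$ with $v_\ell\kappa\ne0$ and $v_\ell c(n,m)\ne0$. Then $c(n\ell,m)$ has sign
$\varepsilon$ and is ramified at $\ell$, so its Tate pairing with $\kappa$ at $\ell$ is
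non-zero. The only other place that can contribute to the sum of the local pairings is
$q'$. Hence $\loc_{q'}c(n\ell,m)\ne0$, and (ii) gives $c(n\ell,m/qq')\ne0$. This
contradicts the choice of $m$. So $m=1$, and (Kol) holds.
\end{proof}

\end{document}
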